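\documentclass{amsart}
\usepackage{amssymb,enumitem}
\DeclareMathOperator{\hdim}{\dim_H}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\BB}{\mathbb B}
\newcommand{\bX}{\mathbf X}
\newcommand{\V}{\mathsf V}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Affinely spread-out Furstenberg sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an optimal $\delta$-discretized dual Furstenberg estimate for arbitrary point sets, under a hypothesis that weakens the spread-out condition of Orponen and Shmerkin in two ways. It is tested on eccentric cells instead of balls, and it only excludes concentration at relative width $(\log 1/\delta)^{-\alpha}$, for some $\alpha<1/2$, instead of a fixed width. The exponent $1/2$ is sharp. We deduce the Marstrand--Mattila projection theorem for uniformly perfect measures on the osculating $k$-planes of a non-degenerate curve, and for Furstenberg measures of random matrix products on all Grassmannians.
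\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Restricted projections}

Call a measure $\nu$ on the Grassmannian $\G(d,k)$ a \emph{Marstrand measure} if the orthogonal projections of every Borel set $E\subset\R^d$ satisfy
\begin{equation}\label{marstrand}
\hdim\Pi_V(E)=\min\{\hdim E,k\}\quad\text{for $\nu$-a.e. }V.
\end{equation}
The invariant measure is one \cite{Mar,Mat}, but large dimension alone does not suffice \cite{KM}. Orponen and Shmerkin \cite{OS} proved \eqref{marstrand} for uniformly perfect measures on $\G(2,1)$ and sets of equal Hausdorff and packing dimension. Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ} removed the condition on $E$. They showed, in all dimensions, that $\nu$ is a Marstrand measure if each ball of radius $r$ centered on its support keeps an $\e$-fraction of its mass at distance $\e r$ from any given Schubert divisor.

This leaves two questions. How fast may the relative width $\e$ decay with $r$? And must the test sets be balls? The second matters because the condition fails for every measure on a smooth curve in $\G(d,k)$ with $d\ge3$: short arcs are nearly straight.

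We use the chart $\theta\mapsto V_\theta=\{(x,\theta^*x):x\in\R^k\}$, where $\theta\in\mathbf G:=\R^{k\times(d-k)}$. The map $\pi_\theta(x,y)=x+\theta y$ has the same kernel as $\Pi_{V_\theta}$. Say that a probability measure $\nu$ on $\R$ is \emph{$\alpha$-perfect} if, for some $r_0>0$,
\[
\nu\bigl(B(x,r(\log 1/r)^{-\alpha})\bigr)\le\tfrac12\nu(B(x,r)),\qquad x\in\R,\ 0<r<r_0.
\]
Our first theorem finds the critical exponent in the plane.

\begin{theorem}\label{thm:plane}
Identify $\theta\in\R$ with $V_\theta\in\G(2,1)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $0<\alpha<1/2$, every $\alpha$-perfect measure is a Marstrand measure.
\item If $\alpha>1/2$, there are an $\alpha$-perfect measure $\nu$ and a compact set $E\subset\R^2$ with $\hdim E\ge1$ such that $\hdim\pi_\theta(E)<1$ for $\nu$-a.e. $\theta$.
\end{enumerate}
\end{theorem}

For instance, the law of $\sum_n\pm(n!)^{-1/3}$ is a Marstrand measure whose support has box dimension zero. Zero-dimensional sets of directions that work for Ahlfors regular $E$ were constructed by Fiedler and Stull \cite{FS}.

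The next two theorems address the second question. Uniform perfectness of $\nu$ will only be used in the form $\nu(B(x,\lambda r))\le C\lambda^c\nu(B(x,r))$, for all $x$, all $\lambda\in(0,1)$ and all small $r$. Ahlfors regular measures of positive dimension have this property.

\begin{theorem}\label{thm:curve}
Let $\phi\colon\R\to\R^d$ be smooth, with $\phi,\phi',\dots,\phi^{(d-1)}$ everywhere linearly independent, and let $1\le k<d$. The image of any uniformly perfect probability measure on $\R$ under $t\mapsto\operatorname{span}\{\phi(t),\dots,\phi^{(k-1)}(t)\}$ is a Marstrand measure on $\G(d,k)$.
\end{theorem}

For Lebesgue measure this is the theorem of Gan, Guo and Wang \cite{GGW}, proved by decoupling; see also \cite{PYZ} for $\G(3,1)$.

\begin{theorem}\label{thm:stationary}
Consider a finitely supported probability measure on $\mathrm{GL}_d(\R)$ whose support generates a semigroup acting strongly irreducibly and proximally on $\wedge^k\R^d$. Its stationary measure on $\G(d,k)$ is a Marstrand measure.
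\end{theorem}

The hypothesis holds for every $k$ if the semigroup is Zariski dense. Projections in such directions govern the dimension of self-affine sets, which Li, Pan and Zhang \cite{LPZ} recently determined in all dimensions for Zariski dense linear parts and the strong open set condition. In Theorem \ref{thm:stationary} the projected set is arbitrary.

\subsection{Discretized formulations}

In place of dyadic cubes, we use nested cells, each of which comes with an affine normalization.

\begin{definition}[Frames]\label{def:frame}
Let $\Lambda\ge2$, let $N\in\N\cup\{\infty\}$, and let $\theta\colon\Omega\to\mathbf G$ be a Borel map on a standard Borel space. A \emph{$\Lambda$-frame of depth $N$} consists of Borel partitions $\mathcal P_n$ of $\Omega$, $0\le n\le N$, and maps
\[
\theta_n\colon\Omega\to\mathbf G,\qquad S_n\colon\Omega\to\mathrm{GL}_k(\R),\qquad T_n\colon\Omega\to\mathrm{GL}_{d-k}(\R)
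\]
that are constant on the cells of $\mathcal P_n$. We require that $\mathcal P_0=\{\Omega\}$ and that each cell of $\mathcal P_n$ is a union of at most $\Lambda$ cells of $\mathcal P_{n+1}$. Writing $u_n:=S_n^{-1}(\theta-\theta_n)T_n^{-1}$, we also require:
\begin{enumerate}[label=(F\arabic*)]
\item $\theta_0$, $S_0^{\pm1}$, $T_0^{\pm1}$, $(S_n^{-1}S_{n+1})^{\pm1}$ and $(T_{n+1}T_n^{-1})^{\pm1}$ have norm at most $\Lambda$;
\item $\|S_m^{-1}S_n\|,\ \|T_nT_m^{-1}\|\le(n+2)^\Lambda2^{-(n-m)/\Lambda}$ for $m\le n$;
\item $\|u_n\|\le(n+2)^\Lambda$.
\end{enumerate}
The frame \emph{reaches scale $\delta$} if $N\le\Lambda\log(1/\delta)$ and $\|S_N\|\|T_N\|\le\Lambda\delta$. The cell of $\mathcal P_n$ containing $\omega$ is $Q_n=Q_n(\omega)$. If $\Omega\subset\mathbf G$, then $\theta$ is the inclusion.
\end{definition}

In the \emph{dyadic frame} on a subset of $[-1,1]^{k\times(d-k)}$, the cells of level $n\ge1$ are the dyadic cubes of side $2^{-n}$, with corners $\theta_n$, and $\theta_0=0$, $S_n=d\,2^{-n/2}\mathrm{Id}$, $T_n=2^{-n/2}\mathrm{Id}$.

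\begin{definition}[Singular levels and affinely spread-out sets]
Let $\nu$ be a measure on a framed space $\Omega$. A level $n$ is \emph{$\beta$-singular for $(\nu,\omega)$} if $\|u_n(\omega)\|>1$, or if there are unit vectors $x,y$ and $c\in\R$ with
\[
\nu\{\omega'\in Q_n(\omega):|x\cdot u_n(\omega')y-c|\le\beta\}>\tfrac12\nu(Q_n(\omega)).
\]
A finite set $\Theta'\subset\Omega$, with uniform probability measure $m_{\Theta'}$, is \emph{$(\beta,\gamma)$-affinely spread-out} if, for at least half of the points $\omega\in\Theta'$, at most $\gamma N$ levels are $\beta$-singular for $(m_{\Theta'},\omega)$.
\end{definition}

Given a finite set $P\subset\R^d$ and shadings $\Theta(p)\subset\mathbf G$, the associated Furstenberg set is
\[
\mathcal F:=\{(\theta,\pi_\theta(p)):p\in P,\ \theta\in\Theta(p)\}.
\]
It parametrizes the affine planes $p+\ker\pi_\theta$. Here is the main result.

\begin{theorem}\label{thm:main}
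Fix $1\le k<d$, $\Lambda\ge2$, $\alpha\in(0,1/2)$ and $\eta>0$. There is $\gamma>0$ such that the following holds for all small $\delta$.

Let $\Theta\subset\mathbf G$ be a $\delta$-separated set with a $\Lambda$-frame of depth $N$ that reaches scale $\delta$. Let $P\subset[-1,1]^d$ be finite, with $|P\cap B(x,r)|\le C_P(r/\delta)^k$ for all $x$ and all $r\ge\delta$. For $p\in P$, let $\Theta(p)\subset\Theta$ be $(N^{-\alpha},\gamma)$-affinely spread-out, with $|\Theta(p)|\ge M$. Then
\[
|\mathcal F|_\delta\ge\delta^\eta\,C_P^{-1}|P|\,M.
\]
The statement is false for every $\alpha>1/2$, already when $d=2$.
\end{theorem}

If $P\subset\delta\Z^d$ is $(\delta,t,\delta^{-\e})$-Frostman, we may take $C_P\lesssim\delta^{\min\{t,k\}-\e}|P|$, and then $|\mathcal F|_\delta\gtrsim\delta^{\eta+\e-\min\{t,k\}}M$. Spread-out shadings are affinely spread-out in the dyadic frame (Proposition \ref{prop:compare}). So Theorem \ref{thm:main} contains the sticky estimate \cite[Theorem 1.9]{OS} and its Frostman and Katz--Tao extension \cite[Theorem 1.6]{CSWZ}. Those papers count the planes $p+V_\theta$; the substitution $\theta\mapsto-\theta^*$, which exchanges $k$ and $d-k$ and takes frames to frames, converts between the two conventions. Under a Frostman condition alone on the shadings, the sharp planar bound is weaker \cite{RW}.

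We do not settle the endpoint $\alpha=1/2$, and we need one frame for all the shadings. We also do not prove the natural conjecture that length measure on an analytic curve is a Marstrand measure whenever the curve lies in no Schubert divisor. Our frames for curves use that $\theta'(t)$ has rank one, which fails for general curves in $\G(4,2)$.

\subsection{Proof strategy and wider connections}

We choose $p$ and $\theta$ at random, reveal $\theta$ one level at a time, and observe $p$ through boxes adapted to the current cell. This gives a two-parameter family of observations, indexed by level and by scale.
\begin{enumerate}[label=(\roman*)]
\item A balance identity shows that entropy along the fibers of $\pi_\theta$ is transported or destroyed, but never created. Hence, in a typical window of levels and scales, the new digits of $\theta$, of $\pi_\theta(p)$ and of the fiber coordinate have mutual information about $1/N$.
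\item In such a window, either the fiber coordinate is essentially constant, or the law of $\pi_\theta(p)$ is invariant under certain translations up to an error of about $N^{-1/2}$. We can compose almost $N^{1/2}$ of these translations. This is the source of the exponent $1/2$.
\item The same identity for $L^{1+\kappa}$ norms has an error term that (ii) makes small.
\end{enumerate}

The idea of playing a product structure inside slabs against spread-outness is taken from \cite{OS}. The passage from small entropy growth to almost invariance goes back to Kaimanovich and Vershik \cite{KV}, and its multiscale use to Hochman \cite{Ho}. Step (ii) is a finitary relative of the high entropy method of Einsiedler and Katok \cite{EK}. The counterexample is an arithmetic construction in the spirit of \cite{KM,OR}. The proof of Theorem \ref{thm:main} uses no inverse theorem, no decoupling, and no reduction to the sticky case.

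\subsection{Notation}

We write $|A|_\delta$ for the number of $\delta$-grid cubes meeting $A$, and $\BB$ for the closed unit ball. The floor $\lfloor\cdot\rfloor$ acts coordinatewise. Logarithms are natural. Entropy, differential entropy and mutual information are $H$, $\mathrm h$ and $I$. We use that relative entropy dominates the squared Hellinger distance $\|\sqrt f-\sqrt g\|_2^2$. We also use that, if $Z$ takes at most $m$ values, changing the law of $(Z,W)$ by $\tau\le1/2$ in total variation changes $H(Z\mid W)$ by $O(\tau\log(m/\tau))$.

\section{Affinely spread-out measures and their basic properties}

\subsection{A weighted estimate}

All our positive results follow from one statement, proved in Sections \ref{s:obs}--\ref{s:proof}.

\begin{proposition}\label{prop:weighted}
Given $d,\Lambda$, $\alpha\in(0,1/2)$ and $\eta>0$, there is $\gamma>0$ such that the following holds for large $N$. Let $\Omega$ have a $\Lambda$-frame of depth $N$ reaching scale $\delta$. Let $\mu$ be a probability measure on $[-1,1]^d$ with $\mu(B(x,r))\le Dr^k$ for $r\ge\delta$. Let $(\nu_p)$ be a Borel family of probability measures on $\Omega$, and set $d\PP_0=d\nu_p(\omega)\,d\mu(p)$.

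Suppose that $\PP_0(\mathcal E)\ge N^{-2}$ and that, for every $(p,\omega)\in\mathcal E$, at most $\gamma N$ levels are $N^{-\alpha}$-singular for $(\nu_p,\omega)$. Then
\begin{equation}\label{weighted}
\sum_{Q\in\mathcal P_N}\Bigl(\sup_p\nu_p(Q)\Bigr)\bigl|\{\pi_{\theta(\omega)}(p):(p,\omega)\in\mathcal E,\ \omega\in Q\}\bigr|_\delta\ge e^{-\eta N}D^{-1}\delta^{-k}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of the estimate in Theorem \ref{thm:main}]
Take $\mu=m_P$, $\nu_p=m_{\Theta(p)}$ and $D=C_P\delta^{-k}/|P|$. Let $\mathcal E$ consist of the pairs $(p,\theta)$ with $\theta\in\Theta(p)$ and at most $\gamma N$ singular levels, so that $\PP_0(\mathcal E)\ge1/2$. By (F3), a cell of $\mathcal P_N$ contains at most $N^{O(1)}$ points of $\Theta$. The left side of \eqref{weighted} is therefore at most $N^{O(1)}M^{-1}|\mathcal F|_\delta$. Since $N\sim\log(1/\delta)$ by (F1), the estimate follows.
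\end{proof}

\begin{theorem}\label{thm:criterion}
Let $\nu$ be a probability measure on a space $\Omega$ with a frame of infinite depth, and let $\alpha\in(0,1/2)$. Suppose that for $\nu$-a.e. $\omega$, the levels $n$ that are $n^{-\alpha}$-singular for $(\nu,\omega)$ have density zero. Then the law of $V_{\theta(\omega)}$ is a Marstrand measure.
\end{theorem}

\begin{proof}
Let $0<t<\min\{\hdim E,k\}$. After scaling, $E$ carries a probability measure $\mu$ on $[-1,1]^d$ with $\mu(B(x,r))\le Cr^t$. Fix $\e>0$, and let $\gamma$ correspond to $\eta=\e/(2\Lambda)$. Put $\delta=e^{-N/\Lambda}$. For large $N$, the first $N$ levels reach scale $\delta$, and $\theta$ varies by at most $\delta$ on each cell of $\mathcal P_N$.

Let $\mathcal E_N$ consist of the pairs $(p,\omega)$ such that $\pi_\theta\mu(B(\pi_\theta p,\delta))\ge\delta^{t-\e}$ and at most $\gamma N$ of the first $N$ levels are $N^{-\alpha}$-singular. With $\nu_p=\nu$, the left side of \eqref{weighted} is $O(\delta^{\e-t})$. With $D=C\delta^{t-k}$, the right side is $\delta^{\e/2-t}/C$. Hence $(\mu\times\nu)(\mathcal E_N)<N^{-2}$ for large $N$. Almost every $\omega$ satisfies the condition on levels for all large $N$. By Borel--Cantelli, for $\nu$-a.e. $\omega$ the measure $\pi_\theta\mu$ has lower local dimension at least $t-\e$ almost everywhere.
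\end{proof}

\subsection{Comparison with spread-out families}

Recall from \cite{OS} that a family $\mathcal J$ of dyadic $\delta$-cubes is \emph{$(\delta,s,C)$-spread-out} if $|\mathcal J'|\le C2^{-s\mathfrak s}|\mathcal J|$ for each $\mathcal J'\subset\mathcal J$ with the following property: for every $\theta\in\bigcup\mathcal J'$ there are at least $\mathfrak s$ dyadic radii $\varrho\in[\delta,1]$ such that $\bigcup\mathcal J'\cap B(\theta,\varrho)$ lies in the $s\varrho$-neighborhood of a hyperplane $\{x\cdot\theta'y=c\}$.

\begin{proposition}\label{prop:compare}
Let $\alpha,\gamma,s\in(0,1]$ and $\e<s\gamma/10$, and let $\delta=2^{-N}$ be small. If $\mathcal J$ is $(\delta,s,\delta^{-\e})$-spread-out in $[-1,1]^{k\times(d-k)}$, then the set of corners of its cubes is $(N^{-\alpha},\gamma)$-affinely spread-out in the dyadic frame.
\end{proposition}

\begin{proof}
Suppose not. Then a random corner $\theta$ has on average more than $\gamma N/2$ singular levels. As $\|u_n\|\le1$, each singular cell has a witnessing slab holding more than half of its corners; fix one. Put $r=\lfloor\frac\alpha2\log_2N\rfloor$. Given a residue class modulo $r$, let $\mathcal N(\theta)$ be the set of $n\in[1,N-2r]$ in that class such that $Q_n(\theta)$ is singular and $\theta$ lies in its slab. For some class, $|\mathcal N(\theta)|$ has mean at least $\gamma N/(5r)$. So $|\mathcal N(\theta)|\ge\gamma N/(10r)$ with probability $\gtrsim\gamma$.

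Pigeonhole the set $\mathcal N=\mathcal N(\theta)$ and, for each $n\in\mathcal N$, the integer coordinates of $Q_n(\theta)$ modulo $3$. There are $2^{O(N/r)}$ possibilities, so we obtain a subfamily with $|\mathcal J'|\ge2^{-o(N)}|\mathcal J|$. Let $n\in\mathcal N$ and $2^{-n-r}<\varrho\le2^{-n}$. A ball of radius $\varrho$ centered in $\bigcup\mathcal J'$ meets that union inside a single cell of level $n$, and hence within $O(N^{-\alpha}2^{-n}+\delta)<s\varrho$ of one hyperplane. We may thus take $\mathfrak s\ge\gamma N/10$, which contradicts $\e<s\gamma/10$.
\end{proof}

\section{Observations and a balance identity}\label{s:obs}

\subsection{Fixing parameters}

We now begin the proof of Proposition \ref{prop:weighted}. Implicit constants depend only on $d,\Lambda,\alpha$. We choose, in this order, a large $\Gamma=\Gamma(\eta)$, a small $\e=\e(\Gamma)$, $\gamma=\e^2$, and a large $N$. A quantity is \emph{negligible} if it is $O_C(N^{-C})$ for every $C$. Set
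\[
\kappa=\Gamma/N,\qquad L=\lceil(\log N)^2\rceil,\qquad\rho=2^{-\lfloor L/(5\Lambda)\rfloor},\qquad\bar N=\lfloor N/L\rfloor.
\]
Note that $\rho$ is negligible. For $0\le t\le\bar N$, write $\bar S_t=S_{tL}$, and define $\bar T_t,\bar\theta_t,\bar Q_t$ likewise. By (F1)--(F3), there is a positive integer $K=O(1)$ with
\begin{gather}
\|\bar S_t^{-1}\bar S_{t+1}\|,\ \|\bar T_{t+1}\bar T_t^{-1}\|\le\rho^4,\qquad
\|\bar S_{t+1}^{-1}\bar S_t\|,\ \|\bar T_t\bar T_{t+1}^{-1}\|\le\rho^{-K},\label{steps}\\
\|S_m^{-1}(\theta-\theta_n)T_m^{-1}\|\le N^{O(1)}4^{-(n-m)/\Lambda}\qquad(m\le n).\label{tail}
\end{gather}
Also $\|S_n\|,\|T_n\|,\|\theta_n\|=O(1)$. Put $h=2K+2$, $t_*=\bar N-h$ and $J=C\bar N$, where $C=O(1)$ is a sufficiently large integer. Scale indices $j$ will satisfy $|j|\le2J$.

\subsection{The observations}

Let $\xi$ be uniform in the unit ball and independent of $(p,\omega)$. Put $\bX=(p,\xi)$ and $X=p+\delta\xi$, and let $Y\in\R^{d-k}$ be the second component of $X$. Under $\PP_0$, the point $X$ has density $O(D\delta^{k-d})$, and it lies in any given ball of radius $r>0$ with probability $O(Dr^k)$.

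\emph{The fiber coordinate.} For a shift $z\in[0,1)^{d-k}$, define
\[
B_{t,j}=\lfloor\rho^{-j}\bar T_tY+z\rfloor,\qquad y_{t,j}=\rho^j\bar T_t^{-1}(B_{t,j}-z).
\]
There are $O(N^2)$ pairs $(t,j)$. By averaging, we can fix $z$ and an event $\mathcal E'\subset\mathcal E$ with $\PP_0(\mathcal E')\ge\frac12N^{-2}$ on which every point $\rho^{-j}\bar T_tY+z$ is at distance at least $N^{-3}$ from the boundary of its unit cube. From now on we work with
\[
\PP:=\PP_0(\,\cdot\mid\mathcal E')\le2N^2\,\PP_0.
\]
Write $B_{t',j'}\prec B_{t,j}$ if $B_{t',j'}$ is a function of $B_{t,j}$ and $\bar Q_{\max\{t,t'\}}$. By the choice of $\mathcal E'$,
\begin{equation}\label{nested}
\|\rho^{j-j'}\bar T_{t'}\bar T_t^{-1}\|\le\rho\ \Longrightarrow\ B_{t',j'}\prec B_{t,j},\qquad
\|\rho^{-j}\bar T_t\|\le\rho^{1/2}\ \Longrightarrow\ B_{t,j}=0.
\end{equation}
In particular $B_{t+1,j}\prec B_{t,j}\prec B_{t,j+1}$ and $B_{t,-1}=0$.

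\emph{The plane.} To account for the dependence of $\omega$ on $p$, we label the cells:
\[
a_t=\min\bigl\{L^2,\lfloor-\log\PP(\bar Q_{t+1}\mid\bX,\bar Q_t)\rfloor\bigr\},\qquad\sigma_t=(\bar Q_t,a_0,\dots,a_{t-1}).
\]
Write $a(\sigma_t)=a_0+\dots+a_{t-1}$. The variable $\sigma_t$ is a function of $(\bX,\bar Q_t)$, and $\sigma_{t+1}$ takes $e^{O(L)}$ values given $\sigma_t$. For each value of $\sigma_{t+1}$, with last label $a_t$,
\begin{equation}\label{label}
\PP(\sigma_{t+1}\mid\bX,\sigma_t)\le e^{-a_t}.
\end{equation}

\emph{The projection.} Let $\zeta_{t,j}\in\R^k$ be independent of each other and of $(\bX,\omega)$, with density proportional to $e^{-|v|}$. Let $G_C$ denote the density of $C\zeta$ for such a vector $\zeta$. Define
\[
C_{t,j}=\rho^{j-1}\bar S_t,\qquad A^s_{t,j}=\pi_{\bar\theta_s}(X)+C_{t,j}\zeta_{t,j}\qquad(s\ge t).
\]
This noise is convenient because $\log G_C$ is $1$-Lipschitz for the norm $|C^{-1}\cdot|$.

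\begin{lemma}\label{lem:noise}
Each of the following replacements multiplies the conditional density of the replaced variable, given $(\bX,\omega)$, by $1$ plus a negligible quantity. Each also changes its joint law with $(\bX,\omega)$ and the other noise variables negligibly in total variation.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $s,s'\ge t$, replacing $A^s_{t,j}$ by $A^{s'}_{t,j}-(\bar\theta_{s'}-\bar\theta_s)y_{t,j}$.
\item If $\|C_{t,j}^{-1}C_{t',j'}\|\le\rho$ and $s\ge t,t'$, replacing $A^s_{t,j}$ by $A^s_{t',j'}+C_{t,j}\zeta_{t,j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), the variable moves by $(\bar\theta_{s'}-\bar\theta_s)(Y-y_{t,j})$, which lies in $\rho N^{O(1)}C_{t,j}\BB$ by \eqref{tail}. In (b), it moves by an element of $\rho|\zeta_{t',j'}|C_{t,j}\BB$. Now use the Lipschitz property.
\end{proof}

Our discrete variables take $e^{O(N)}$ values, so these replacements change their conditional entropies negligibly. By (b), once $\sigma_s$ and a finer observation are known, a coarser one carries negligible information about them.

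A \emph{state} is a triple $U=(\sigma_s,A^s_{t,j},B_{t',j'})$ with $t,t'\le s$. We abbreviate $U_{t,j}=(\sigma_t,A^t_{t,j},B_{t,j})$. If $f_U$ is the density of $U$ with respect to counting and Lebesgue measure, the \emph{weight} of $U$ is
\[
w(U)=D^{-1}e^{a(\sigma_s)}f_U(U).
\]

\begin{lemma}\label{lem:weights}
If $|j-j'|\le1$, then $w(U)\le e^{O((s+1)L)}$, and so $w(U)^\kappa\le e^{O(\Gamma)}$. Moreover $w(U_{t,J})\le1$.
\end{lemma}
\begin{proof}
By \eqref{label}, $\PP(\sigma_s\mid\bX)\le e^{-a(\sigma_s)}$. Hence $w(U)$ is bounded by the supremum of
\[
2N^2D^{-1}\,\EE_0\bigl[G_C(v-\pi_\vartheta X)\mathbf 1_{Y\in\mathsf B}\bigr]
\]
over $v$ and over the possible values $C$, $\vartheta$, $\mathsf B$ of $C_{t,j}$, $\bar\theta_s$ and the box defined by $B_{t',j'}$. The set where $Y\in\mathsf B$ and $\pi_\vartheta X$ lies in a given translate of $C[0,1]^k$ has diameter at most $\rho^je^{O((s+1)L)}$, while $|\det C|\ge\rho^{jk}e^{-O((s+1)L)}$. Summing over translates gives the first bound. For $U_{t,J}$, the density bound on $X$ gives $w\lesssim N^2\delta^{k-d}|\mathsf B|\le e^{O(N)}\rho^J$, and this is at most $1$ by the choice of $J$.
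\end{proof}

We also have to transfer the hypothesis from $\PP_0$ to $\PP$. Call a level $n\le N-L$ \emph{bad} at a sample point if $\|u_n\|>1$ or
\begin{equation}\label{bad}
\sup_{|x|=|y|=1,\ c\in\R}\PP\bigl(|x\cdot u_ny-c|\le\tfrac12N^{-\alpha}\bigm|\bX,Q_n\bigr)>0.6.
\end{equation}

\begin{lemma}\label{lem:bad}
The expected number of bad levels is at most $2\gamma N$.
\end{lemma}
\begin{proof}
The relative entropy of $\PP$ with respect to $\PP_0$ is at most $\log(2N^2)$. Apply the chain rule along each residue class modulo $L$, and then Pinsker's inequality. We find that on average there are $O(L\log N)$ levels $n$ at which the two laws of $Q_{n+L}$ given $(\bX,Q_n)$ differ by more than $0.1$ in total variation. By \eqref{tail}, $u_n$ has negligible oscillation on each cell of $\mathcal P_{n+L}$. So any other bad level is $N^{-\alpha}$-singular for $(\nu_p,\omega)$.
\end{proof}

\subsection{The balance identity}

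Let $B\prec B'$, and consider the states $U=(\sigma_s,A^s_{t,j},B)$ and $\widehat U=(\sigma_s,A^s_{t,j},B')$. We measure the refinement in two ways:
\begin{align*}
\mathcal H^s_{t,j}(B\to B')&=H(B'\mid U),\\
\mathcal W^s_{t,j}(B\to B')&=\EE\,w(U)^\kappa-\EE\,w(\widehat U)^\kappa=\EE\bigl[w(U)^\kappa\,\mathsf F(\PP(B'\in\cdot\mid U))\bigr].
\end{align*}
Here $\mathsf F(\mathbf p)=1-\sum_ip_i^{1+\kappa}$. This function is concave and $2$-Lipschitz in $\ell^1$, and $0\le\mathsf F(\mathbf p)\le\kappa H(\mathbf p)$. Both $\mathcal H$ and $\mathcal W$ are non-negative, and additive along $B\prec B'\prec B''$.

Let $\mathcal D$ stand for either of them. Fix positive integer steps $r,q$, write $t'=t+r$ and $j'=j+q$, and define
\begin{gather*}
\mathsf D_{t,j}=\mathcal D^t_{t,j}(B_{t,j}\to B_{t,j'}),\qquad\Phi_{t,j}=\mathcal D^{t'}_{t,j}(B_{t',j}\to B_{t,j}),\\
M_0=\mathsf D_{t,j}-\mathcal D^{t'}_{t,j}(B_{t,j}\to B_{t,j'}),\qquad
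M_1=\mathcal D^{t'}_{t,j}(B_{t',j}\to B_{t',j'})-\mathsf D_{t',j},\\
M_2=\mathcal D^{t'}_{t,j}(B_{t',j'}\to B_{t,j'})-\Phi_{t,j'}.
\end{gather*}
Splitting $\mathcal D^{t'}_{t,j}(B_{t',j}\to B_{t,j'})$ once at $B_{t,j}$ and once at $B_{t',j'}$ gives
\begin{equation}\label{balance}
M_0+M_1+M_2=(\mathsf D_{t,j}-\mathsf D_{t',j})+(\Phi_{t,j}-\Phi_{t,j'}).
\end{equation}
Each $M_i$ compares one refinement of the fiber coordinate before and after more information is revealed: about the plane for $M_0$, and about the projection for $M_1$ and $M_2$.

\subsection{Most windows are almost products}

A \emph{window} is a pair $(t,j)$ with $1\le t<t_*$ and $-1\le j<J$. There are $\sim(N/L)^2$ windows. To each we attach
\begin{gather*}
\tau=t-1,\qquad s=\tau+h,\qquad\vartheta=\bar\theta_s-\bar\theta_\tau,\qquad y^+=y_{\tau,j+h},\\
A^\pm=A^\tau_{\tau,j\pm h},\qquad B^\pm=B_{\tau,j\pm h},\qquad\V=(\sigma_\tau,A^-,B^-),
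\end{gather*}
and the two \emph{defects}
\[
d_1=I(B^+;A^++\vartheta y^+\mid\V,\sigma_s),\qquad d_2=I(\sigma_s;(A^+,B^+)\mid\V).
\]

\begin{lemma}\label{lem:defect}
The sum of $d_1+d_2$ over all windows is $O(N)$.
\end{lemma}
\begin{proof}
We omit negligible errors. Use \eqref{balance} with $\mathcal D=\mathcal H$, $r=h$ and $q=2h$, at the points $(\tau,j-h)$. Conditioning reduces entropy, so $M_0\ge0$ by Lemma \ref{lem:noise}(a) and $M_1,M_2\ge0$ by Lemma \ref{lem:noise}(b). Each $\mathsf D$ and each $\Phi$ is $O(L)$. On each of the $O(1)$ cosets of $h\Z\times2h\Z$, the right side telescopes to $O(N/L)$ such terms. Thus $\sum M_2=O(N)$.

By \eqref{steps} and \eqref{nested}, $B_{s,j+h}\prec B^-\prec B^+$. Lemma \ref{lem:noise}(a), the chain rule and Lemma \ref{lem:noise}(b) give, in turn,
\begin{align*}
d_1&=I(B^+;A^s_{\tau,j+h}\mid\sigma_s,A^s_{\tau,j-h},B^-)\\
&\le I(B^+;A^s_{\tau,j+h}\mid\sigma_s,A^s_{\tau,j-h},B_{s,j+h})=M_2.
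\end{align*}
Finally, $d_2=H(\sigma_s\mid U_{\tau,j-h})-H(\sigma_s\mid U_{\tau,j+h})$ by Lemma \ref{lem:noise}(b). Both entropies are $O(L)$, so the sum over $j$ is $O(L)$ for each $t$.
\end{proof}

\section{Flattening inside a window}\label{s:flat}

\subsection{Main result}

Fix a window and $i\in\{1,2\}$. With $r=q=1$, the term $M_i$ concerns a refinement $B\prec B'$ and two states
\[
U=(\sigma_{t+1},A,B),\qquad U'=(\sigma_{t+1},A',B),
\]
where $A=A^{t+1}_{t,j}$ and
\[
(A',B,B')=\begin{cases}(A^{t+1}_{t+1,j},\,B_{t+1,j},\,B_{t+1,j+1}),&i=1,\\(A^{t+1}_{t,j+1},\,B_{t+1,j+1},\,B_{t,j+1}),&i=2.\end{cases}
\]
Let $C\zeta$ and $C'\zeta'$ be the noise terms of $A$ and $A'$, and put $B^0=B_{\tau,j}$. From \eqref{steps} and \eqref{nested} we have $\|C^{-1}C'\|\le\rho$ and
\begin{equation}\label{sandwich}
B^-\prec B\prec B'\prec B^0\prec B^+,\qquad
\rho^{j+2K}\bar S_\tau\BB\subset C'\BB\subset C\BB\subset\rho^{j+3}\bar S_\tau\BB.
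\end{equation}
Define the random variables
\[
\Delta=\log^+\bigl(w(U')/w(U)\bigr),\qquad\mathsf h=H\bigl(\PP(B'\in\cdot\mid U')\bigr)=O(L).
\]
The first measures concentration of the projection, and the second measures branching along the fiber. They are rarely large together.

\begin{proposition}\label{prop:interaction}
The sum of $\EE[\Delta\mathsf h]$ over all windows and both values of $i$ is $O(\e N^2)$.
\end{proposition}

Let $f$ and $f'$ be the densities of $A$ and $A'$ given $(\sigma_{t+1},B)$. They are the convolutions of one probability measure with $G_C$ and $G_{C'}$. Put
\[
\mathcal S=\{f'>e^{\e L}f\},\qquad X^\flat=\pi_{\bar\theta_{t+1}}(X).
\]
We have $f'\le|\det C/\det C'|f\le e^{O(L)}f$. The Lipschitz property of $\log f$ and $\log f'$ then gives
\begin{equation}\label{Delta}
\Delta\le\e L+O(L)\mathbf 1_{X^\flat\in\mathcal S}+|\zeta|+|\zeta'|.
\end{equation}
It also shows that $f'\gtrsim e^{\e L}f$ on $\mathcal S+O(1)C'\BB$. On a set $v+C\BB$ we have $f\sim f(v)$, and the mean of $f'$ is $\lesssim(f'*G_C)(v)\lesssim f(v)$. Therefore
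\begin{equation}\label{sparse}
\mathcal S+O(1)C'\BB\ \text{ has density }O(e^{-\e L})\text{ in every translate of }C\BB.
\end{equation}

\subsection{Almost invariance}

Let $d_1(\V)$ and $d_2(\V)$ be the defects computed for a fixed value of $\V$. Let $\mathfrak n(\V)$ be the expected number of bad levels in $[\tau L,(s-1)L]$ given $\V$. Call $\V$ \emph{thin} if $B^0$ takes one value with conditional probability at least $1-\e$.

\begin{lemma}\label{lem:flat}
If $\V$ is not thin and $d_1(\V)+d_2(\V)\le L^3/N$, then
\[
\PP(X^\flat\in\mathcal S\mid\V)\lesssim\frac{\mathfrak n(\V)}{\e L}+o(1).
\]
\end{lemma}

\begin{proof}
Everything in this proof is conditioned on $\V$.

\emph{Step 1: almost invariant translations.} Let $b$ and $\sigma$ denote values of $B^+$ and $\sigma_s$; they determine $y^+(b)$ and $\vartheta(\sigma)$. Let $\varphi_b$ and $\varphi_{b,\sigma}$ be the square roots of the densities of $A^+$ given $b$ and given $(b,\sigma)$. Let $\psi_\sigma$ be the square root of the density of $A^++\vartheta y^+$ given $\sigma$. Writing $\mathsf T_v$ for translation by $v$, we have
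\begin{equation}\label{hellinger}
\EE\|\mathsf T_{\vartheta(\sigma)y^+(b)}\varphi_{b,\sigma}-\psi_\sigma\|_2^2\le d_1(\V),\qquad\EE\|\varphi_{b,\sigma}-\varphi_b\|_2^2\le d_2(\V).
\end{equation}
So $g(b,\sigma):=\|\mathsf T_{\vartheta(\sigma)y^+(b)}\varphi_b-\psi_\sigma\|_2\le2$ has mean square $O(L^3/N)$. The same is true if $b$ and $\sigma$ are sampled independently. Indeed, $I(B^+;\sigma_s)\le d_2(\V)$, and any two probabilities satisfy $p'\le2p+2(\sqrt p-\sqrt{p'})^2$.

Hence all $b$ outside a set of probability $O(1/L)$ satisfy $\EE_\sigma\,g(b,\sigma)^2\le L^4/N$. Since $\V$ is not thin, two such values $b_1,b_2$ correspond to different values of $B^0$. By the choice of $\mathcal E'$, the vector $v=y^+(b_1)-y^+(b_2)$ satisfies
\begin{equation}\label{v}
N^{-3}\rho^j\le|\bar T_\tau v|\lesssim\rho^{j-h}.
\end{equation}
Let $\mathcal G$ be the set of $\sigma$ with $g(b_1,\sigma),g(b_2,\sigma)\le L^3N^{-1/2}$. It has probability at least $1-2L^{-2}$. For $\sigma\in\mathcal G$ we have $\|\mathsf T_{\vartheta(\sigma)v}\varphi_{b_1}-\varphi_{b_2}\|_2\le2L^3N^{-1/2}$. So the probability density $\lambda=\varphi_{b_1}^2$ satisfies
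\begin{equation}\label{invariance}
\|\mathsf T_{(\vartheta(\sigma)-\vartheta(\sigma'))v}\lambda-\lambda\|_1\le8L^3N^{-1/2},\qquad\sigma,\sigma'\in\mathcal G.
\end{equation}

\emph{Step 2: the translations generate a net.} For $\tau L\le n\le(s-1)L$, call a cell $Q\in\mathcal P_n$ \emph{usable} if the event
\[
\mathcal A_n=\{\sigma_s\in\mathcal G\text{ and }n\text{ is not bad}\}
\]
has probability greater than $0.6$ given $Q_n=Q$. By Markov's inequality, there is a point $\omega^*$ such that all but $O(\mathfrak n(\V)+1)$ of the cells $Q_n(\omega^*)$ are usable. Along $\omega^*$, put
\[
\mathsf E_n=|T_nv|\,S_n,\qquad y_n=T_nv/|T_nv|.
\]
By (F1), $\|(\mathsf E_n^{-1}\mathsf E_{n+1})^{\pm1}\|\le\Lambda^2$.

Suppose that $Q_n(\omega^*)$ is usable. Let $\mathcal Z$ be the finite set of values that the vector $S_n^{-1}(\bar\theta_s-\theta_n)T_n^{-1}y_n$ takes on $\mathcal A_n$ within this cell. By \eqref{tail} the vector differs negligibly from $u_ny_n$, so $\mathcal Z\subset2\BB$. Since $\V$ is a function of $(\bX,Q_n)$ and independent noise, conditioning on it does not affect the probability in \eqref{bad}. Thus, given $Q_n$, the probability that $n$ is not bad and $|x\cdot u_ny_n-c|\le\frac12N^{-\alpha}$ is at most $0.6$, for all unit $x$ and all $c$. It follows that $\mathcal Z$ has width at least $\frac12N^{-\alpha}$ in every direction. Equivalently, the convex hull of $\mathcal Z-\mathcal Z$ contains $\frac12N^{-\alpha}\BB$.

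Choose $z_1,\dots,z_k\in\mathcal Z-\mathcal Z$ with maximal determinant in absolute value. By Cramer's rule, that convex hull lies in $\sum_l[-1,1]z_l$. Let $R$ be a power of $2$ with $R^2\sim N^{(1/2-\alpha)/2}$. Every point of $R^2\BB$ is then within $O(1)$ of an integer combination of the $z_l$ with coefficients $O(R^2N^\alpha)$. Each $\mathsf E_nz_l$ is one of the translations in \eqref{invariance}. By the triangle inequality,
\begin{equation}\label{net}
\|\mathsf T_{\mathsf E_nz'}\lambda-\lambda\|_1\lesssim L^3R^2N^{\alpha-1/2}=o(1/\log N)
\end{equation}
for all $z'$ in an $O(1)$-net of $R^2\BB$. This is where $\alpha<1/2$ is essential.

\emph{Step 3: $\lambda$ has almost full entropy.} Let $Z$ have density $\lambda$. For $\mathsf E\in\mathrm{GL}_k(\R)$, put
\[
\mathsf e(\mathsf E)=H(\lfloor\mathsf E^{-1}Z\rfloor)+\log|\det\mathsf E|.
\]
Counting the cells of one grid that meet a cell of the other shows that
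\begin{equation}\label{mono}
-O(1)\le\mathsf e(\mathsf E)-\mathsf e(\mathsf E')\le\log|\det\mathsf E/\det\mathsf E'|+O(1)\quad\text{if }\mathsf E'\BB\subset\mathsf E\BB.
\end{equation}
At a usable level, let $z'$ be independent of $Z$ and uniform on a $1$-separated subset of the net with $\gtrsim R^{2k}$ points. Set $Z'=\mathsf E_n^{-1}Z+z'$. Conditioning further on $Z$, we see that
\[
H(\lfloor Z'\rfloor\mid\lfloor R^{-2}Z'\rfloor)\ge2k\log R-O(1).
\]
This conditional entropy involves $R^{2k}$ symbols. By \eqref{net}, the bound therefore holds for $\mathsf E_n^{-1}Z$ in place of $Z'$. In other words, $\mathsf e(R^2\mathsf E_n)-\mathsf e(\mathsf E_n)=O(1)$. By \eqref{mono}, $\mathsf e(R\mathsf E_{n'})=\mathsf e(\mathsf E_n)+O(1)$ whenever $|n'-n|\le c\log N$, for a small constant $c>0$.

Cut $[\tau L,(s-1)L]$ into $O(L/\log N)$ blocks of length about $c\log N$. The quantity $\mathsf e(R\mathsf E_n)$ changes by $O(1)$ across a block containing a usable level. Across any other block it changes by at most a constant times the length, by \eqref{mono}. So its total change is $O(\mathfrak n(\V))+o(L)$. By \eqref{v} and \eqref{steps},
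\[
R\mathsf E_{\tau L}\BB\supset\rho^{j+1}\bar S_\tau\BB,\qquad R\mathsf E_{(s-1)L}\BB\subset\rho^{j+2K}\bar S_\tau\BB.
\]
We conclude that
\begin{equation}\label{full}
\mathsf e(\rho^{j+1}\bar S_\tau)-\mathsf e(\rho^{j+2K}\bar S_\tau)\le O(\mathfrak n(\V))+o(L).
\end{equation}

\emph{Step 4: conclusion.} Call the cells of the two nested grids in \eqref{full} large and small. Let $\mathcal S^*$ be a union of small cells that occupies a fraction $O(e^{-\e L})$ of each large cell. Conditioning on whether $Z\in\mathcal S^*$ shows that the left side of \eqref{full} is at least $\e L\,\PP(Z\in\mathcal S^*)-O(1)$. By \eqref{sandwich} and \eqref{sparse}, it follows that $\lambda$ gives mass $O(\mathfrak n(\V)/(\e L))+o(1)$ to every translate of
\[
\mathcal S^\dagger=\mathcal S+\rho^{j+2K}\bar S_\tau\BB.
\]
The set $\mathcal S^\dagger$ is determined by $(B^+,\sigma_s)$. If $X^\flat\in\mathcal S$ and $|\zeta_{\tau,j+h}|\le L$, then \eqref{tail} gives
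\[
A^++(\bar\theta_{t+1}-\bar\theta_\tau)y^+\in\mathcal S^\dagger.
\]
Finally, by \eqref{hellinger} and the definition of $\mathcal G$, the law of $A^+$ given $(B^+,\sigma_s)$ is on average within $o(1)$, in total variation, of a translate of $\lambda$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:interaction}}

By \eqref{Delta},
\[
\EE[\Delta\mathsf h]\lesssim\e L^2+L+L\,\EE[\mathsf h\mathbf 1_{\V\text{ thin}}]+L^2\,\PP(\V\text{ not thin},\ X^\flat\in\mathcal S).
\]
The state $U'$ determines $\sigma_\tau$ and $B^-$. By both parts of Lemma \ref{lem:noise}, up to a negligible error $A^-$ is a function of $U'$ and independent noise. We may therefore condition on $\V$ as well as $U'$ in the definition of $\mathsf h$, at negligible cost in the mean. Now $B'$ is a function of $(B^0,\sigma_{t+1})$, and $B^0$ takes $e^{O(L)}$ values given $\V$. Fano's inequality gives $\EE[\mathsf h\mathbf 1_{\V\text{ thin}}]\lesssim\e L+1$.

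By Lemma \ref{lem:defect}, the average defect over all windows is $O(L^2/N)$. So $d_1(\V)+d_2(\V)>L^3/N$ has average probability $O(1/L)$. By Lemma \ref{lem:bad}, the average of $\EE\,\mathfrak n(\V)$ is $O(\gamma L)$. Lemma \ref{lem:flat} now shows that the average of $\EE[\Delta\mathsf h]$ is $O((\e+\gamma/\e+o(1))L^2)=O(\e L^2)$.\qed

\section{Proof of the weighted estimate}\label{s:proof}

\subsection{An almost monotone quantity}

Use \eqref{balance} with $\mathcal D=\mathcal W$ and $r=q=1$, and put
\[
\Psi_t=\sum_{j=-1}^{J-1}\mathsf D_{t,j}.
\]
We claim that, up to negligible errors,
\begin{equation}\label{signs}
M_0\ge0,\qquad M_i\ge-\kappa^2e^{O(\Gamma)}\,\EE[\Delta\mathsf h]\quad(i=1,2).
\end{equation}

For $M_0$, Lemma \ref{lem:noise}(a) lets us replace $A^{t+1}_{t,j}$ by $A^t_{t,j}$ in the second term. We are then comparing $U=U_{t,j}$ with $\widetilde U=(\sigma_{t+1},A^t_{t,j},B_{t,j})$, whose weight is defined by the same formula. Since $U$ is a function of $(\bX,\sigma_t)$ and independent noise, \eqref{label} gives
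\[
w(\widetilde U)=e^{a_t}\,\PP(\sigma_{t+1}\mid U)\,w(U)\le w(U).
\]
This and the concavity of $\mathsf F$ show that $M_0\ge0$.

For $i=1,2$, use the notation of Section \ref{s:flat}. By concavity, $\EE[w(U)^\kappa\mathsf F(\PP(B'\in\cdot\mid U))]$ does not increase if we condition on $(U,U')$ instead of $U$. By Lemma \ref{lem:noise}(b), we may then condition on $U'$ alone. Hence
\[
M_i\ge-\EE\bigl[(w(U')^\kappa-w(U)^\kappa)\,\mathsf F(\PP(B'\in\cdot\mid U'))\bigr].
\]
The difference of weights is at most $\kappa\Delta\,w(U')^\kappa$, and the last factor lies in $[0,\kappa\mathsf h]$. Lemma \ref{lem:weights} completes the proof of \eqref{signs}.

Sum \eqref{balance} over all windows. We have $\Phi_{t,-1}=0$ and $\Phi_{t,J}\ge0$. By Proposition \ref{prop:interaction} and the choice of $\e$,
\[
\Psi_{t_*}\le\Psi_1+\Gamma^2e^{O(\Gamma)}\e+o(1)\le\Psi_1+1.
\]
Lemma \ref{lem:weights} gives $w(U_{1,j})^\kappa\le2$, so $\mathsf D_{1,j}=O(\kappa L)$. Therefore
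\begin{equation}\label{Psi}
\Psi_{t_*}=O(\Gamma).
\end{equation}

\subsection{Recovering the projection}

Write $t=t_*$ and $\sigma=\sigma_t$. Let $W_j=\EE[w(U_{t,j})^\kappa\mid\sigma]$, and let $W_j'$ be the same quantity with $B_{t,j+1}$ in place of $B_{t,j}$. Then $W_j\ge W_j'$ and $\Psi_t=\EE\sum_j(W_j-W_j')$. Convolution does not increase $L^{1+\kappa}$ norms, so Lemma \ref{lem:noise}(b) gives $W_j'\le W_{j+1}$ up to a negligible error.

Let $j_*=j_*(\sigma)\in[-1,J)$ be the largest integer $j$ with $\rho^{-j}\|\bar T_t\|\le\rho^{1/2}$. Summing over $j_*\le j<J$, and using $W_J\le1$ and \eqref{Psi}, we get $\EE W_{j_*}=O(\Gamma)$. By Jensen's inequality and the choice of $\Gamma$,
\[
\EE\log w(U_{t,j_*})\le\frac N\Gamma\log O(\Gamma)\le\frac{\eta N}2.
\]
Since $B_{t,j_*}=0$ by \eqref{nested}, the left side equals
\[
-\log D+\EE\,a(\sigma)-H(\sigma)-\mathrm h(A^t_{t,j_*}\mid\sigma).
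\]

We have $N-tL=O(L)$, so $\|\bar S_t\|\|\bar T_t\|\le e^{O(L)}\delta$. Hence $\EE|A^t_{t,j_*}-\pi_\theta(p)|\le e^{O(L)}\delta$. If $\Pi$ is the $\delta$-cube containing $\pi_\theta(p)$, it follows that
\[
\mathrm h(A^t_{t,j_*}\mid\sigma)\le H(\Pi\mid\sigma)+k\log\delta+O(L).
\]
The labels have total entropy $O(\bar N\log L)=o(N)$, so $H(\sigma,\Pi)\le H(Q_N,\Pi)+o(N)$. Also $\EE\,a_m\ge H(\bar Q_{m+1}\mid\bX,\bar Q_m)-2$ for each $m$. Together with $\PP\le2N^2\PP_0$, this gives
\[
\EE\,a(\sigma)\ge H(Q_N\mid\bX)-o(N)\ge-\EE\log\nu_p(Q_N)-o(N).
\]
Combining these estimates,
\[
H(Q_N,\Pi)+\EE\log\sup_p\nu_p(Q_N)\ge\log(D^{-1}\delta^{-k})-\eta N.
\]
By Jensen's inequality, the left side is at most the logarithm of the sum in \eqref{weighted}. This proves Proposition \ref{prop:weighted}.\qed

\section{Examples and applications}

\subsection{Measures on the line}

\begin{lemma}\label{lem:grid}
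Let $\nu$ be a probability measure on $\R$, and let $\e>0$. Some translate of the dyadic grid has the following property for $\nu$-a.e. $t$. For all $n$ outside a set of density zero, the points of $Q_n(t)$ within $n^{-\e}2^{-n}$ of its endpoints have mass at most $n^{-\e/2}\nu(Q_n(t))$.
\end{lemma}
\begin{proof}
For a random translate, the total mass of such points has mean at most $2n^{-\e}$. So the cells of level $n$ that violate the bound have expected mass at most $2n^{-\e/2}$. Thus, almost surely, $\sum1/n$ converges over the exceptional levels of $t$. By Kronecker's lemma these levels have density zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}\textup{(i)}]
Choose $\alpha<\alpha'<1/2$ and $\e=(\alpha'-\alpha)/2$. On each unit interval of the grid from Lemma \ref{lem:grid}, use the grid intervals as cells, with $S_n=T_n=2^{-n/2}$. Let $n$ be large and not exceptional, and consider an interval of radius $n^{-\alpha'}2^{-n}$ meeting $Q_n$. It either lies within $n^{-\e}2^{-n}$ of an endpoint, or the concentric interval of radius $\frac13n^{-\e}2^{-n}$ lies in $Q_n$. In both cases its intersection with $Q_n$ has mass at most $\frac12\nu(Q_n)$. Apply Theorem \ref{thm:criterion}.
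\end{proof}

The law of $\sum_l\pm r_l$, with independent fair signs, is $\alpha$-perfect if for every small $r$ some $r_l$ lies in $(r(\log1/r)^{-\alpha},r/4]$. Indeed, flipping the $l$-th sign preserves the measure, and it takes the smaller ball into the larger ball minus the smaller one. This covers the example after Theorem \ref{thm:plane}.

\subsection{Sharpness of the exponent}

\begin{proof}[Proof of Theorem \ref{thm:plane}\textup{(ii)}]
Fix $1/2<a<\alpha$ and $c>0$ with $2ac+1/2<a$. Choose rapidly increasing integers $N_m=4n_mq_m$ with $q_m=a\log_2N_m+O(1)$. Put $\mathsf Q_m=2^{q_m}$ and $\mathsf H_m=2^{\lfloor cq_m\rfloor}$.

Obtain $\mathcal T$ from $\N$ by deleting, in each interval $(N_m/4,N_m]$, the integers that are not $0$ or $-1$ modulo $q_m$. Let $\nu$ be the law of $\theta=\sum_{l\in\mathcal T}\pm2^{-l}$. The gaps of $\mathcal T$ near $l$ are at most $a\log_2l+O(1)$, so $\nu$ is $\alpha$-perfect.

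Let $E\subset[0,1]^2$ consist of the points $(x,y)$ whose base $\mathsf Q_m$ digits satisfy, for every $m$,
\[
x_i<\mathsf Q_m/\mathsf H_m\quad(3n_m<i\le4n_m),\qquad y_j<\mathsf H_m\quad(n_m<j\le2n_m),
\]
with all other binary digits of $y$ equal to zero. At each stage, the binary digits forbidden to $x$ are as many as those allowed to $y$, and they come later. The natural measure on $E$ thus gives mass $O(r)$ to $r$-balls, and $\hdim E\ge1$.

Fix $m$ and drop it from the notation. We can write
\[
\theta=\theta'+\sum_{n<i\le4n}\epsilon_i\mathsf Q^{-i}+O(2^{-N}),
\]
where $\theta'\in\mathsf Q^{-n}\Z$ and the $\epsilon_i$ are independent and uniform in $\{\pm1,\pm3\}$. For $(x,y)\in E$, multiplying out gives
\[
x+\theta y=\theta y'+x'+\sum_{3n<i\le4n}\Bigl(x_i+\sum_{n<j\le2n}\epsilon_{i-j}y_j\Bigr)\mathsf Q^{-i}+O(n\mathsf H2^{-N}).
\]
Here $y'$ collects the digits of $y$ from earlier stages and takes $2^{o(N)}$ values, while $x'\in\mathsf Q^{-3n}\Z$ is bounded.

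By the Salem--Zygmund inequality \cite{SZ}, the trigonometric polynomial with coefficients $\epsilon_i$ has supremum $O(\sqrt{n\log n})$ outside an event of probability $1/n$. When this bound holds, Plancherel's theorem shows that for \emph{every} $(x,y)\in E$ the vector of the $n$ bracketed integers has Euclidean norm
\[
\lesssim\sqrt n\,\bigl(\mathsf Q/\mathsf H+\mathsf H\sqrt{n\log n}\bigr)\lesssim\sqrt n\,\mathsf Q/\mathsf H.
\]
There are at most $(O(\mathsf Q/\mathsf H))^n$ such integer vectors. Hence
\begin{equation}\label{small}
|\pi_\theta(E)|_{2^{-N}}\le2^{o(N)}\mathsf Q^{4n}\mathsf H^{-n}=2^{(1-c/4+o(1))N}.
\end{equation}
For $\nu$-a.e. $\theta$ this holds for all large $m$, so $\hdim\pi_\theta(E)\le1-c/4$.
\end{proof}

The same example proves the last assertion of Theorem \ref{thm:main}. Let $N=N_m$ and $\delta=2^{-N}$. Let $P$ consist of the points of $E$ truncated to $N$ binary digits, so that $C_P\lesssim\delta|P|$. Let every shading equal the set $\Theta$ of truncated sums $\theta$ that obey the Salem--Zygmund bound. The cells of level $l$ fix the signs up to position $l$, the center $\theta_l$ is the partial sum, and $S_l=T_l=2^{-l/2}$.

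For $l\le N-2q$, consider the next two signs after position $l$. They show that an interval of radius $N^{-\alpha}2^{-l}$ holds at most a quarter of all the truncated sums in a cell of level $l$. Only a fraction $o(1)$ of the sums was discarded, so $\Theta$ is $(N^{-\alpha},o(1))$-affinely spread-out. Yet \eqref{small} gives $|\mathcal F|_\delta\le\delta^{c/5-1}|\Theta|$.

\subsection{Non-degenerate curves}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Use the grid from Lemma \ref{lem:grid} with $\e=1/(8d)$. It suffices to work on a short grid interval. After a rotation, the planes have the form $V_{\theta(t)}$ there.

We first compute $\theta'$. Let $\mathsf P(t)$ be the invertible $k\times k$ matrix whose rows $\mathsf p^{(i)}(t)$, $0\le i<k$, are the first $k$ coordinates of $\phi^{(i)}(t)$. For $f_X=\phi\cdot X$, we have
\[
(f_X^{(i)}(t))_{i<k}=\mathsf P(t)\,\pi_{\theta(t)}X.
\]
Take $X=(-\theta(t_0)y,y)$ and differentiate at $t_0$. Only the last coordinate can be nonzero, so $\theta'=\mathbf a\mathbf b^*$, where $\mathbf a=\mathsf P^{-1}e_k$ and $\mathbf b$ is smooth.

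Differentiating the relations $\mathsf p^{(i)}\cdot\mathbf a=\delta_{i,k-1}$ shows that $\mathsf p^{(i)}\cdot\mathbf a^{(l)}$ is $0$ for $i+l<k-1$ and $\pm1$ for $i+l=k-1$. So $\mathbf a,\dots,\mathbf a^{(k-1)}$ are independent. Next suppose that $\mathbf b^{(l)}(t_0)\cdot y=0$ for all $l<d-k$. Then $f_X^{(k-1)}(t)=O(|t-t_0|^{d-k+1})$, so $f_X^{(i)}(t_0)=0$ for all $i<d$, and $X=0$. Thus $\mathbf b,\dots,\mathbf b^{(d-k-1)}$ are independent too.

Let $\mathsf S(t,r)$ have columns $r^i\mathbf a^{(i)}(t)/i!$, $0\le i<k$, and define $\mathsf R(t,r)$ from $\mathbf b$ in the same way. We have $\|\mathsf S(t,r)^{-1}\|\lesssim r^{1-k}$. By Taylor's formula, for $|s|\le1$,
\[
\mathsf S(t,r)^{-1}\mathsf S(t+rs,r)=\Bigl(\tbinom li s^{l-i}\Bigr)_{l,i}+O(r),\qquad\mathsf S(t,r')=\mathsf S(t,r)\operatorname{diag}\bigl((r'/r)^i\bigr),
\]
and likewise for $\mathsf R$. For a grid interval with left endpoint $t_n$ and length $r=2^{-n}$, set
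\[
\theta_n=\theta(t_n),\qquad S_n=C_0r^{1/2}\mathsf S(t_n,r),\qquad T_n=r^{1/2}\mathsf R(t_n,r)^*.
\]
The formulas above give (F1) and (F2). They also give, at the point $t_n+rs$,
\[
x\cdot u_ny=C_0^{-1}\int_0^s\Bigl(\sum_ix_i\varsigma^i\Bigr)\Bigl(\sum_ly_l\varsigma^l\Bigr)d\varsigma+O(r).
\]
So $\|u_n\|\le1$ if $C_0$ is large. For unit $x,y$, the main term is a polynomial of degree less than $d$ whose derivative has norm $\sim1$. Hence $\{|x\cdot u_ny-c|\le n^{-1/4}\}$ is covered by $O(1)$ intervals of length $O(n^{-1/(4d)}r)$. Each of them either lies within $n^{-\e}r$ of an endpoint, or remains inside $Q_n$ after dilation by a factor $\gtrsim n^{\e}$. At non-exceptional levels, uniform perfectness shows that together they carry $o(\nu(Q_n))$ of the mass of $Q_n$. Apply Theorem \ref{thm:criterion} with $\alpha=1/4$.
\end{proof}

\subsection{Furstenberg measures}

Let $\omega=(h_1,h_2,\dots)$ be independent matrices with the law in Theorem \ref{thm:stationary}. Let $\lambda_1\ge\dots\ge\lambda_d$ be the Lyapunov exponents, and put $\chi_l=\lambda_1+\dots+\lambda_l$. We use the following standard facts; see \cite[Chapters III--V]{BL} and \cite{BQ}.
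\begin{enumerate}[label=(\alph*)]
\item We have $\lambda_k>\lambda_{k+1}$. The stationary measure $\nu$ is the law of a random plane $V(\omega)$ with $V(h_1,h_2,\dots)=h_1V(h_2,h_3,\dots)$. It gives zero mass to every hyperplane of $\wedge^k\R^d$.
\item For $\e>0$ and a unit vector $w\in\wedge^k\R^d$, we have $|\wedge^k(h_1\cdots h_n)^*w|\ge e^{n(\chi_k-\e)}$ outside an event of probability $O(e^{-cn})$. The constants depend on $\e$ but not on $w$.
\item For each $l$, we have $\|\wedge^l(h_1\cdots h_n)\|\le e^{n(\chi_l+\e)}$ outside an event of probability $O(e^{-cn})$. This follows from submultiplicativity and Hoeffding's inequality.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:stationary}]
The cells will be the cylinder sets. Write
\[
h_1\cdots h_n=p_no_n,\qquad o_n\in\mathrm O(d),\qquad p_n=\begin{pmatrix}P_n&0\\\theta_n^*P_n&R_n\end{pmatrix}.
\]
Almost surely $V(\omega)=V_\theta$ and $o_nV(h_{n+1},\dots)=V_{\tilde u_n}$ for some $\theta,\tilde u_n\in\mathbf G$. With $\bar\lambda=(\lambda_k+\lambda_{k+1})/2$, put
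\[
\tilde S_n=e^{n\bar\lambda}(P_n^*)^{-1},\qquad T_n=e^{-n\bar\lambda}R_n^*.
\]
The identity $V_\theta=p_nV_{\tilde u_n}$ reads $\theta-\theta_n=\tilde S_n\tilde u_nT_n$. We take $S_n=(n+1)^{1/8}\tilde S_n$.

Given $h_1,\dots,h_n$, the plane $V_{\tilde u_n}$ has law $o_n\nu$. By (a) and compactness, the probability that a unit linear form is at most $\beta$ in absolute value on its unit Pl\"ucker vector tends to $0$ with $\beta$, uniformly in the form. Both $1$ and the entries of $\tilde u_n$ are Pl\"ucker coordinates divided by the first one. So the variables $\tilde u_n$ are tight, and
\begin{equation}\label{nonconc}
\sup_{|x|=|y|=1,\ c\in\R}\PP\bigl(|x\cdot u_ny-c|\le n^{-1/4}\bigm|Q_n\bigr)\to0\quad\text{uniformly}.
\end{equation}

The matrix $H=p_m^{-1}p_n=o_mh_{m+1}\cdots h_no_n^{-1}$ is block triangular, with diagonal blocks $P=P_m^{-1}P_n$ and $R=R_m^{-1}R_n$. Taking $n=m+1$ gives (F1), and also $\theta_{m+1}-\theta_m=\tilde S_mw_mT_m$ with $w_m$ bounded. In general,
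\begin{gather*}
|\det P|=|\wedge^kH^*(e_1\wedge\dots\wedge e_k)|,\\
\|P^{-1}\|\le\frac{\|\wedge^{k-1}H\|}{|\det P|},\qquad\|R\|\le\frac{\|\wedge^{k+1}H\|}{|\det P|}.
\end{gather*}
By (b) and (c), $\|P^{-1}\|\le e^{-(n-m)(\lambda_k-2\e)}$ and $\|R\|\le e^{(n-m)(\lambda_{k+1}+2\e)}$ outside an event of probability $O(e^{-c(n-m)})$. Since the individual steps are bounded, there are $c_1,c_2>0$ such that
\[
\Xi_m:=\sup_{n\ge m}e^{c_1(n-m)}\max\{\|\tilde S_m^{-1}\tilde S_n\|,\|T_nT_m^{-1}\|\}
\]
satisfies $\PP(\Xi_m>\xi)\lesssim\xi^{-c_2}$ for all $m$ and $\xi\ge1$. Tightness gives $\theta_n\to\theta$ in probability. Summing the increments of $\theta_n$, we obtain $\|\tilde u_m\|\lesssim\Xi_m^2$.

It follows that $\sum_nn^{-1}\PP(\|u_n\|>1)<\infty$, so the levels with $\|u_n\|>1$ almost surely have density zero. By Borel--Cantelli, almost every $\omega$ lies, for some integer $\Lambda$, in the set $\Omega_\Lambda$ where (F1)--(F3) hold at all levels. By martingale convergence, $\PP(\Omega_\Lambda\mid Q_n)\to1$ almost everywhere on $\Omega_\Lambda$. In view of \eqref{nonconc}, Theorem \ref{thm:criterion} applies with $\alpha=1/4$ to the measure conditioned on $\Omega_\Lambda$, for each large $\Lambda$.
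\end{proof}

\end{document}
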